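\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cK}{\mathcal K(n,\Lambda,m)}
\newcommand{\cS}{\mathcal S}

\title[K\"ahler spaces with Dini continuous Ricci potentials]{Structure of K\"ahler spaces with Dini continuous Ricci potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C55; Secondary: 53C23, 32W20}
\keywords{Bakry-\'Emery Ricci curvature, Ricci potential, Gromov-Hausdorff topology, tangent cone, Dini condition}

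\begin{document}

\begin{abstract}
We study compact K\"ahler manifolds on which $\Ric+\ddb f$ is bounded below, when nothing is known about $f$ except a modulus of continuity. We prove that the Cheeger-Colding theory holds whenever this modulus satisfies the Dini condition. There is a volume comparison, tangent cones of non-collapsed limits are metric cones, and under a two-sided bound the singular set has real codimension at least four. No holomorphic vector field, Sobolev constant, background metric or bound on a derivative of $f$ is assumed. The Dini condition is sharp: for any other modulus, volume doubling and volume convergence fail in every complex dimension $n\ge2$.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $Y$ be a non-collapsed Gromov-Hausdorff limit of manifolds with Ricci curvature bounded below. Write $\cS$ for the set of points of $Y$ having a non-Euclidean tangent cone, and $\cS_k$ for the set of points at which no tangent cone splits off $\mathbb R^{k+1}$. By the work of Cheeger-Colding [CC1], [CC2], all tangent cones of $Y$ are metric cones and $\dim\cS_k\le k$. Cheeger-Colding-Tian [CCT], Cheeger [Ch] and Tian-Wang [TW] showed that the singular set is smaller under integral curvature conditions. With a view to K\"ahler-Ricci solitons, Wang-Zhu carried this theory over to the Bakry-\'Emery Ricci curvature. Their K\"ahler result reads as follows.

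\begin{theo}[{[WZ]}]\label{thm-wz}
Let $(M_i,\omega_i;p_i)$ be Fano manifolds of complex dimension $n$ with $\vol(B_{p_i}(1))\ge v>0$. Let $f_i$ be potentials of reductive holomorphic vector fields such that
$$\Ric(\omega_i)+\ddb f_i\ge-\Lambda\omega_i,\qquad |\nabla f_i|\le A,$$
and $\|\Ric(\omega_i)+\ddb f_i-\omega_i\|_{L^1}\to0$. Then a subsequence converges to a space whose tangent cones are metric cones, and $\cS=\cS_{2n-4}$.
\end{theo}

The holomorphic vector field is essential to their proof. It makes $\ddb f$ equal to the full Hessian of $f$, so that the comparison theorems of Wei-Wylie [WW] apply. It is also a severe restriction. Every metric $\omega\in2\pi c_1(M)$ satisfies $\Ric(\omega)+\ddb f=\omega$ for its Ricci potential $f$, but $\nabla f$ is holomorphic only if $\omega$ is a soliton.

In this paper we determine the regularity of $f$ that the theory requires. By a \emph{modulus} we mean a continuous, nondecreasing, concave function $m\not\equiv0$ on $[0,\infty)$ with $m(0)=0$. It is a \emph{Dini modulus} if
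$$\eta(r)=\int_0^r\frac{m(s)}s\,ds<\infty.$$

\begin{defi}
For $\Lambda\ge0$, the class $\cK$ consists of all compact connected K\"ahler manifolds $(M,\omega)$ of complex dimension $n$ which carry a smooth function $f$ with
$$\Ric(\omega)+\ddb f\ge-\Lambda\omega,\qquad |f(x)-f(y)|\le m(d(x,y)).$$
Here $d$ is the distance of $\omega$ itself.
\end{defi}

Our main result is the following structure theorem.

\begin{theo}\label{thm-main}
Let $m$ be a Dini modulus. There are $r_0=r_0(n,\Lambda,m)>0$ and $C=C(n)$ such that on every manifold in $\cK$,
\begin{align}\label{bishop-gromov}
\frac{\vol(B_x(r))}{r^{2n}}\le C\,\frac{\vol(B_x(\rho))}{\rho^{2n}},\qquad\forall~0<\rho\le r\le r_0.
\end{align}
In particular, any sequence $(M_i,\omega_i;p_i)$ in $\cK$ subconverges in the pointed Gromov-Hausdorff topology to a length space $Y$. If moreover $\vol(B_{p_i}(1))\ge v>0$, then:

i) every tangent cone of $Y$ is a metric cone;

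ii) $\dim\cS_k\le k$, $\cS_{2k+1}=\cS_{2k}$ and $\cS=\cS_{2n-2}$;

iii) the volume measures converge to the Hausdorff measure $\mathcal H^{2n}$;

iv) $Y$ is a topological $2n$-manifold near each point of $Y\setminus\cS$.
\end{theo}

A weak upper bound removes the singularities of codimension two.

\begin{theo}\label{thm-codim4}
In the non-collapsed case of Theorem \ref{thm-main}, suppose that for some constant $\Lambda'$ and every $D>0$,
\begin{align}\label{upper}
\int_{B_{p_i}(D)}\big(|\Ric(\omega_i)+\ddb f_i|-\Lambda'\big)_+\,d{\rm v}\to0.
\end{align}
Then $\cS=\cS_{2n-4}$.
\end{theo}

Taking $m(r)=Ar$, we get Theorem \ref{thm-wz} without the vector fields and without the Fano condition. Theorem \ref{thm-codim4} also applies to any non-collapsed sequence of metrics $\omega_i\in2\pi c_1(M_i)$ with uniformly H\"older continuous Ricci potentials. By Perelman's estimates [ST], the time slices of a normalized K\"ahler-Ricci flow on a Fano manifold form such a sequence. In that case the codimension bound is part of the Hamilton-Tian conjecture, proved by Tian-Zhang for $n\le3$ [TZ] and by Chen-Wang [CW] and Bamler [Ba] in general. We see that this part needs nothing from the flow beyond Perelman's estimates.

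The hypothesis on $m$ cannot be weakened.

\begin{theo}\label{thm-sharp}
Let $n\ge2$ and let $m$ be a modulus which is not Dini. Then $\mathcal K(n,0,m)$ contains a sequence of tori of volume $1$, with $\Ric+\ddb f=0$ and with volumes of unit balls bounded below, which converges to a flat torus of real dimension $2n-2$. The volume doubling constants of these tori, at scales tending to zero, are unbounded.
\end{theo}

Earlier extensions of the Cheeger-Colding theory use either the full Hessian of the potential [WZ], [ZZ], or an integral or Kato bound on the negative part of the Ricci curvature [PW], [TZ], [CMT]. The class $\cK$ provides neither. Guo-Phong-Song-Sturm [GPSS] obtain Gromov-Hausdorff precompactness from bounds on the volume density relative to a background metric, but not the structure of the limits. When that density is H\"older continuous for a fixed background, Li-Wang-Zheng recently proved a global $C^{2,\alpha}$-estimate [LWZ], so no degeneration occurs. In our setting the complex manifold varies, and both collapsing and singularities do occur.

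Our proofs do not use comparison geometry on $(M,\omega)$. Instead we replace $\omega$, at each scale, by a metric with a pointwise lower Ricci bound.

\begin{theo}\label{thm-approx}
Let $m$ be a Dini modulus and $(M,\omega)\in\cK$. For $t=r^2$ with $0<r\le r_0(n,\Lambda,m)$, there is a K\"ahler metric $\omega_t\in[\omega]$, with distance $d_t$, such that
$$\Ric(\omega_t)\ge-r^{-2}\omega_t,\qquad\Big|\log\frac{\omega_t^n}{\omega^n}\Big|\le C(n)\,m(r),$$
and
\begin{align}\label{distance}
|d_t-d|\le C(n)\sqrt{\eta(r)}\,(d+r).
\end{align}
\end{theo}

No volume bound is assumed here. The metrics $\omega_t$ solve a twisted form of the continuity equation of La Nave-Tian [LT] and Rubinstein [Ru]; Berman used the same equation to regularize potentials [Be]. The idea of exchanging a bounded Ricci potential for a lower Ricci bound by solving a Monge-Amp\`ere equation appears in K. Zhang's work on the partial $C^0$-estimate [Zh]. The new point is that one can follow distances and heat kernels along the whole path $t\to0$, with an error at scale $r$ which is \emph{linear} in $m(r)$. As in the work of Carron-Mondello-Tewodrose [CMT], we detect metric cones by a monotone heat kernel quantity.

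The paper is arranged as follows. Section 1 collects estimates for the heat kernel and the resolvent. In Section 2 we construct $\omega_t$ and estimate its variation. Theorem \ref{thm-approx} is proved in Section 3. In Section 4 we prove a monotonicity formula, which yields (\ref{bishop-gromov}) and the cone structure. Section 5 completes the proofs of Theorem \ref{thm-main} and Theorem \ref{thm-codim4}. Section 6 is an appendix containing the examples of Theorem \ref{thm-sharp}.

\vskip3mm

\section{Heat kernel estimates and other comparison lemmas}

We identify a K\"ahler metric $g$ with its form and put $\Delta=\tr_g\ddb$, which is half the Riemannian Laplacian. Gradients, Hessians and volumes are the Riemannian ones. We write $\|\cdot\|$ for the supremum norm, and $C$ denotes constants depending only on $n$. Thus $\Delta u^2=2u\Delta u+|\nabla u|^2$, and the Bochner formula is
\begin{align}\label{bochner}
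\Delta|\nabla u|^2=|\nabla^2u|^2+2\langle\nabla u,\nabla\Delta u\rangle+\Ric(\nabla u,\nabla u).
\end{align}
For smooth functions $G$ and $u$ there is a vector field $V$ such that
\begin{align}\label{div-form}
\begin{split}
&(\ddb G)(\nabla u,J\nabla u)\le\dv V+C|\nabla G||\nabla u||\nabla^2u|,\\
&|V|\le|\nabla G||\nabla u|^2.
\end{split}
\end{align}
Indeed, the left side is the mean of $\nabla^2G(X,X)$ over $X=\nabla u$ and $X=J\nabla u$. In both cases $|\nabla X|=|\nabla^2u|$, and
$$\nabla^2G(X,X)=\dv((XG)X)-(XG)\,\dv X-dG(\nabla_XX).$$

In the rest of this section $(M,g)$ is compact with $\Ric\ge-g$. Let $P_s=e^{s\Delta}$, fix $x\in M$, and let $H_s=H_s(x,\cdot)$ be the heat kernel. Write $d_x={\rm dist}_g(x,\cdot)$. We use the following known estimates. For all $s>0$,
\begin{align}
&P_s(d_x^2)(x)\le C(s+s^2),\qquad\int_M\frac{|\nabla H_s|^2}{H_s}\,d{\rm v}\le C(1+s^{-1}),\label{moments}\\
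&(1-e^{-s})|\nabla P_sk|^2\le P_s(k^2)-(P_sk)^2.\label{reverse}
\end{align}
These come from the Laplacian comparison, the integrated Li-Yau inequality [LY], and the reverse Poincar\'e inequality [BGL], respectively. For $0<s\le4$ we have the Gaussian bounds [LY], [St],
\begin{align}\label{gaussian}
C^{-1}e^{-d_x^2/s}\le\vol(B_x(\sqrt s))\,H_s\le Ce^{-d_x^2/(3s)}.
\end{align}
Hamilton's gradient estimate [Ha] then gives
$$s|\nabla\log H_s|^2\le C\log(\|H_{s/2}\|/H_s)\le C(1+d_x^2/s).$$
Combining this with (\ref{gaussian}), we obtain
\begin{align}
(1+\sqrt s\,|\nabla\log H_s|)^3H_s&\le CH_{4s},&&0<s\le1,\label{kernel-1}\\
\|H_s\|+\|\nabla H_s\|&\le CH_2(x,x),&&1\le s\le2.\label{kernel-2}
\end{align}

Our integral estimates will be stated in terms of the resolvents
$$R^{(\beta)}=(1-\beta\Delta)^{-1}=\frac1\beta\int_0^\infty e^{-s/\beta}P_s\,ds,\qquad R=R^{(1)}.$$
The value $Rk(x)$ is the integral of $k$ against a probability measure, so the Cauchy-Schwarz inequality applies to it. Also $R\Delta k=Rk-k$. For $k\ge0$ and $\beta\le1$,
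\begin{align}\label{rescale}
R^{(\beta)}k\le\beta^{-1}Rk,\qquad\int_0^4P_sk\,ds\le CRk.
\end{align}

\begin{lem}\label{resolvent}
Suppose that $\Ric\ge-\lambda g$ with $0<\lambda\le1$. Let $k$ be a continuous function, $u$ a smooth function and $V$ a smooth vector field.

i) If $|k(x)-k(y)|\le1+{\rm dist}_g(x,y)$ for all $x,y$, then
$$\|Rk-k\|+\|\nabla Rk\|\le C.$$

ii) $R|\nabla^2u|^2\le C(\|\nabla u\|+\|\Delta u\|)^2$.

iii) $\|\nabla Ru\|\le(1+\lambda)\big\|R|\nabla u|\big\|$ and $\|R^2\dv V\|\le C\big\|R|V|\big\|$.
\end{lem}

\begin{proof}
By (\ref{moments}), $P_s\big((k-k(x))^2\big)(x)\le C(1+s)^2$. With (\ref{reverse}) this gives
$$|P_sk-k|+|\nabla P_sk|\le C(s^{-1/2}+s).$$
Integrating against $e^{-s}ds$, we get i).

Next, (\ref{moments}) gives $\int|\nabla H_s|\,d{\rm v}\le C(1+s^{-1/2})$. Hence
\begin{align}\label{R-div}
\|R\,\dv V\|\le C\|V\|.
\end{align}
By (\ref{bochner}),
$$|\nabla^2u|^2\le\Delta|\nabla u|^2-2\,\dv(\Delta u\,\nabla u)+4(\Delta u)^2+|\nabla u|^2.$$
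Applying $R$ and using (\ref{R-div}), we get ii).

Finally, let $\vec R=(1+\frac12\Delta_H)^{-1}$, where $\Delta_H$ is the Hodge Laplacian on $1$-forms. Then $\nabla R=\vec R\nabla$ and $R\,\dv=\dv\vec R$. The Weitzenb\"ock formula and the maximum principle give $|e^{-s\Delta_H/2}V|\le e^{\lambda s/2}P_s|V|$. Therefore
$$|\vec RV|\le\Big(1-\frac\lambda2-\Delta\Big)^{-1}|V|=\sum_{j\ge0}\Big(\frac\lambda2\Big)^jR^{j+1}|V|\le(1+\lambda)\big\|R|V|\big\|.$$
Together with (\ref{R-div}), this proves iii).
\end{proof}

\vskip3mm

\section{Integral estimates along a Monge-Amp\`ere path}

Let $(M,\omega)\in\cK$ with $m$ a Dini modulus, and put
$$\alpha=\Ric(\omega)+\ddb f\ge-\Lambda\omega.$$
By concavity,
\begin{align}\label{concave}
m(s)\le m(r)\Big(1+\frac sr\Big),\quad m(r)\le\eta(r),\quad\sum_{k\ge0}m(2^{-k/2}r)\le C\eta(r).
\end{align}
Since $m(r)\ge m(1)r$ for $r\le1$, we may restrict to those $t$ which are so small that $\Lambda t\le m(\sqrt t)\le1$.

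By the theorem of Aubin and Yau [Au], [Ya], for each $t>0$ there is a unique smooth function $F_t$ with
\begin{align}\label{ma}
\omega_t=\omega+t\ddb F_t>0,\qquad\omega_t^n=e^{F_t-f}\omega^n.
\end{align}
It depends smoothly on $t$ by the implicit function theorem. We have
\begin{align}\label{ricci-formula}
\Ric(\omega_t)=\alpha-\ddb F_t=\alpha+\frac{\omega-\omega_t}t.
\end{align}
This gives two lower bounds,
\begin{align}\label{two-bounds}
\Ric(\omega_t)\ge-\frac{\omega_t}t,\qquad\Ric(\omega_t)\ge-\Lambda\omega_t-(1-\Lambda t)\ddb F_t.
\end{align}
The first allows us to apply Section 1 to $\omega_t/t$. The second will be used through (\ref{div-form}).

Let $R_t=(1-t\Delta_{\omega_t})^{-1}$ be the resolvent of $\omega_t/t$, and let $q_t=\partial_t(tF_t)$. Differentiating (\ref{ma}) gives $\Delta_{\omega_t}q_t=\partial_tF_t=(q_t-F_t)/t$. Thus
\begin{align}\label{evolution}
q_t=R_tF_t,\qquad\partial_t\omega_t=\ddb q_t,\qquad t\,\partial_tF_t=(R_t-1)F_t.
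\end{align}

\begin{lem}\label{initial}
As $t\to0$, $F_t\to f$ and $\omega_t\to\omega$ uniformly on $M$.
\end{lem}

\begin{proof}
In this proof the constants may depend on $(M,\omega,f)$. The maximum principle applied to $F_t-f$ gives $F_t-f=O(t)$. Let $u=\tr_\omega\omega_t$, and let $-B$ be a negative lower bound for the bisectional curvature of $\omega$. By the Aubin-Yau inequality and (\ref{ricci-formula}),
$$\Delta_{\omega_t}(\log u-BtF_t)\ge-\frac{\tr_\omega\Ric(\omega_t)}u-Bn=\frac{u-n-t\,\tr_\omega\alpha}{tu}-Bn.$$
So $u\le n+O(t)$ at a maximum point of $\log u-BtF_t$, and hence everywhere. As $\omega_t^n/\omega^n\to1$, all eigenvalues of $\omega_t$ relative to $\omega$ tend to $1$.
\end{proof}

The modulus of $f$ refers to $d$, while the estimates of Section 1 refer to $d_t$. We link the two by a continuity argument. Call $T>0$ \emph{admissible} if
\begin{align}\label{admissible}
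d\le2d_t+\sqrt t,\qquad\forall~0<t\le T.
\end{align}

\begin{lem}\label{integral}
Let $t$ be admissible and $\epsilon=m(\sqrt t)$. Then, with respect to $g=\omega_t/t$,
\begin{align}
&\|F_t-f\|\le C\epsilon,\qquad|F_t(x)-F_t(y)|\le C\epsilon\,(1+{\rm dist}_g(x,y)),\label{c0}\\
&\|\Delta q_t\|\le C\epsilon,\qquad R_t|\nabla^2q_t|^2+R_t|\nabla F_t|^2\le C\epsilon^2.\label{l2}
\end{align}
\end{lem}

\begin{proof}
Fix $x$ and let $b=d(x,\cdot)$. By (\ref{admissible}) and Lemma \ref{resolvent} i), $|R_sb-b|\le C_0\sqrt s$ for all $s\le t$, where $C_0=C_0(n)$. Hence
$$w_s=\epsilon\Big(1+\frac{b+2C_0\sqrt s}{\sqrt t}\Big)$$
satisfies $s\,\partial_sw_s\ge(R_s-1)w_s$. By (\ref{evolution}), both functions $z_s=\pm(F_s-f(x))-w_s$ satisfy $s\,\partial_sz_s\le(R_s-1)z_s$. The right side is nonpositive at a maximum point, so $\max z_s$ is nonincreasing in $s$. Its limit as $s\to0$ is nonpositive by Lemma \ref{initial} and (\ref{concave}). Evaluating at $x$ and $s=t$, we get $|F_t(x)-f(x)|\le C\epsilon$. The second estimate in (\ref{c0}) follows from this, (\ref{admissible}) and (\ref{concave}).

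We now drop the index $t$. Since $q=RF$ and $\Delta q=q-F$, Lemma \ref{resolvent} i) gives $\|\nabla q\|+\|\Delta q\|\le C\epsilon$. Then $R|\nabla^2q|^2\le C\epsilon^2$ by Lemma \ref{resolvent} ii).

It remains to estimate $\nabla F$. The arithmetic-geometric mean inequality, applied to $\omega/t=g-\ddb F$, gives
$$n-\Delta F\ge ne^{(f-F)/n}\ge n+f-F.$$
So $\Delta F\le C\epsilon$. The function $w=q-F+\|q-F\|$ therefore satisfies $0\le w\le C\epsilon$ and $\Delta w\ge-C\epsilon$. Hence
$$|\nabla w|^2\le\Delta w^2+C\epsilon^2,$$
and $R|\nabla w|^2\le C\epsilon^2$. Since $\nabla F=\nabla q-\nabla w$, the lemma follows.
\end{proof}

We record these estimates in a scale-free form.

\begin{defi}\label{path}
Let $0<\epsilon,\lambda\le1$. A smooth family of K\"ahler metrics $g_a$ $(0\le a\le1)$ on $M$ is an $(\epsilon,\lambda)$-path if for each $a$ there is a smooth function $G$ such that
\begin{align}
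&\Ric(g_a)\ge-\lambda g_a,\qquad\Ric(g_a)\ge-\epsilon g_a-\ddb G,\qquad R|\nabla G|^2\le\epsilon^2,\label{path-1}\\
&R|Q|^2\le\epsilon^2,\qquad|\tr\,Q|\le\epsilon,\qquad\text{where }Q=\partial_ag_a.\label{path-2}
\end{align}
The resolvent and the norms are those of $g_a$.
\end{defi}

The reverse of an $(\epsilon,\lambda)$-path is again one.

\begin{cor}\label{is-path}
Let $2t$ be admissible and $0<\lambda\le1$. Then $g_a=\omega_{(1+a)t}/(\lambda t)$ is an $(\epsilon,\lambda)$-path with $\epsilon=C\lambda^{-1/2}m(\sqrt t)$, provided $\epsilon\le1$.
\end{cor}

\begin{proof}
Let $t'=(1+a)t$ and $\beta=\lambda/(1+a)$. The resolvent of $g_a$ is the operator $R^{(\beta)}$ of the metric $\omega_{t'}/t'$. Take $G=(1-\Lambda t')F_{t'}$ and use (\ref{two-bounds}), (\ref{evolution}), (\ref{l2}) and (\ref{rescale}).
\end{proof}

\vskip3mm

\section{A distance comparison theorem}

The bound (\ref{path-2}) does not control the change of length of an individual curve. We therefore compare Lipschitz functions. For a metric $g$ put
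$$L(u)=\big\|R|\nabla u|^2\big\|^{1/2}\le\|\nabla u\|.$$
We first show that smoothing hardly increases this quantity.

\begin{lem}\label{contraction}
Suppose that $g$ satisfies (\ref{path-1}). Then for smooth $u$ and $\frac12\le\beta\le2$,
$$R^{(\beta)}|\nabla Ru|^2\le(1+C\epsilon)L(u)^2.$$
\end{lem}

\begin{proof}
Assume $L(u)=1$ and let $h=Ru$. By Lemma \ref{resolvent} iii), $|\nabla h|\le2$. Since $\Delta h=h-u$,
$$2\langle\nabla h,\nabla\Delta h\rangle\ge|\nabla h|^2-|\nabla u|^2.$$
We insert this in (\ref{bochner}) and estimate the Ricci term by (\ref{path-1}) and (\ref{div-form}). The term $C|\nabla G||\nabla h||\nabla^2h|$ is at most $|\nabla^2h|^2+C|\nabla G|^2$. Thus
$$(1-\Delta)|\nabla h|^2\le|\nabla u|^2+\dv V+C(\epsilon+|\nabla G|^2),\qquad|V|\le4|\nabla G|.$$
Applying the positive operator $R^{(\beta)}R$ gives
$$R^{(\beta)}|\nabla h|^2\le1+C\epsilon+R^{(\beta)}R\,\dv V.$$
Since $R^{(\beta)}R=\big(\beta^{-1}+(1-\beta^{-1})R^{(\beta)}\big)R^2$, the last term is at most $C\epsilon$ by Lemma \ref{resolvent} iii).
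\end{proof}

The next lemma moves a function from one end of a path to the other. In its statement and proof, a subscript $a$ on an operator or a norm refers to $g_a$.

\begin{lem}\label{transport}
Let $g_a$ be an $(\epsilon,\lambda)$-path and $u$ a smooth function. Then there is a smooth function $u'$ such that for $\frac12\le\beta\le2$,
\begin{align}
R_1^{(\beta)}|\nabla u'|_1^2&\le(1+C\epsilon)L_0(u)^2,\label{tr-1}\\
|\nabla u'|_1&\le(1+\lambda)(1+C\epsilon)L_0(u),\label{tr-2}\\
\|u'-u\|&\le C\sup|\nabla u|_0.\label{tr-3}
\end{align}
\end{lem}

\begin{proof}
Assume $L_0(u)=1$. Put
$$h=R_0u,\qquad h_a=R_ah,\qquad\ell_a=L_a(h_a),\qquad D_a=\|\Delta_ah_a\|=\|h_a-h\|.$$
Two applications of Lemma \ref{contraction} give $\ell_0^2\le1+C\epsilon$. Since $|\nabla h|_0\le2$, Lemma \ref{resolvent} i) gives $D_0\le C$.

Fix $a$, and let $B^2=\ell_a^2+D_a^2$. A dot will denote $\partial_a$, so that $\dot\Delta=-\langle Q,\ddb\,\cdot\,\rangle$. From $h_a=Rh_a-R\Delta h_a$ and Lemma \ref{resolvent} we get
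$$\|\nabla h_a\|\le CB,\qquad R|\nabla^2h_a|^2\le CB^2.$$
Hence $k=\langle Q,\ddb h_a\rangle$ satisfies $R|k|\le C\epsilon B$. Differentiating $(1-\Delta)h_a=h$ gives $\dot h_a=-Rk$, and so
\begin{align}\label{hdot}
\|\dot h_a\|\le C\epsilon B.
\end{align}
Moreover $|\nabla\dot h_a|^2=\Delta\dot h_a^2-2\dot h_a(\dot h_a+k)$, which yields
\begin{align}\label{grad-hdot}
R|\nabla\dot h_a|^2\le C\epsilon^2B^2.
\end{align}

Now let $w=|\nabla h_a|^2$ and $U=Rw$, so that $\ell_a^2=\|U\|$. As $w\le CB^2$, Lemma \ref{resolvent} gives $\|\nabla U\|+\|\Delta U\|\le CB^2$ and $R|\nabla^2U|^2\le CB^4$. We have
$$\dot U=R\big(\dot w-\langle Q,\ddb U\rangle\big),\qquad|\dot w|\le|Q|w+2|\nabla h_a||\nabla\dot h_a|.$$
By (\ref{path-2}), (\ref{grad-hdot}) and the Cauchy-Schwarz inequality,
\begin{align}\label{Udot}
\|\dot U\|\le C\epsilon B^2.
\end{align}
By (\ref{hdot}) and (\ref{Udot}), the Lipschitz functions $\ell_a^2$ and $D_a^2$ have derivatives bounded by $C\epsilon(\ell_a^2+D_a^2)$. Gronwall's inequality gives $B\le C$ on $[0,1]$, and then $\ell_1^2\le1+C\epsilon$.

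Set $u'=R_1h_1$. Then (\ref{tr-1}) follows from Lemma \ref{contraction}, and (\ref{tr-2}) from Lemma \ref{resolvent} iii). Finally, $\|u-h\|\le C\sup|\nabla u|_0$, while $\|h-h_1\|$ and $\|h_1-u'\|=\|R_1\Delta_1h_1\|$ are at most $D_1\le C$. Since $\sup|\nabla u|_0\ge1$, we obtain (\ref{tr-3}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
Suppose first that $t=r^2\le r_0^2$ is admissible. Put
$$\lambda=\eta(r),\qquad t_k=2^{-k}t,\qquad\tau_k=\lambda t_k.$$
By Corollary \ref{is-path}, for $k\ge1$ the metrics $\omega_s/\tau_k$ $(t_k\le s\le t_{k-1})$ form an $(\epsilon_k,\lambda)$-path. By (\ref{concave}),
$$\sum_k\epsilon_k\le C\lambda^{-1/2}\eta(r)=C\sqrt\lambda,$$
which is less than $1$ if $r_0$ is small.

Fix $N$. Start with a smooth function $u$ which is $1$-Lipschitz for one of the two metrics $\omega_t$, $\omega_{t_N}$. Apply Lemma \ref{transport} along the $N$ paths in succession until the other metric is reached. Consecutive scales $\tau_k$ differ by a factor $2$, so the left side of (\ref{tr-1}), with $\beta=\frac12$ or $\beta=2$, is the input for the next step. Precisely, if $\tilde u$ and $\tilde\omega$ are the function and the unscaled metric at the start of the $k$-th path, then
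$$\big\|(1-\tau_k\Delta_{\tilde\omega})^{-1}|\nabla\tilde u|^2_{\tilde\omega}\big\|\le\prod_j(1+C\epsilon_j)\le1+C\sqrt\lambda.$$
By (\ref{tr-2}), every function produced in this way is $(1+C\sqrt\lambda)$-Lipschitz for the corresponding unscaled metric. By (\ref{tr-3}), the last one differs from $u$ by at most $C\sum_k\sqrt{\tau_k}\le C\sqrt\lambda\,r$.

Letting $u$ approximate a distance function, we conclude that
$$d_t\le(1+C\sqrt\lambda)\,d_{t_N}+C\sqrt\lambda\,r,\qquad d_{t_N}\le(1+C\sqrt\lambda)\,d_t+C\sqrt\lambda\,r.$$
As $N\to\infty$, Lemma \ref{initial} gives (\ref{distance}). For small $r_0$ it also gives
\begin{align}\label{improved}
d\le\frac32d_t+\frac12\sqrt t.
\end{align}

All sufficiently small $t$ are admissible by Lemma \ref{initial}. Admissibility is a closed condition, and by (\ref{improved}) it is also open in $(0,r_0^2]$. Hence every $t\le r_0^2$ is admissible. The remaining assertions are contained in (\ref{two-bounds}) and (\ref{c0}).
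\end{proof}

From now on we decrease $r_0$ whenever necessary. Theorem \ref{thm-approx} identifies the blow-up limits of $\cK$, collapsed or not.

\begin{cor}\label{blow-up}
Let $(M_j,\omega_j)\in\cK$, $x_j\in M_j$ and $\rho_j\to0$. Define $r_j$ by $\rho_j=r_j\,\eta(r_j)^{1/4}$, and put
$$\omega_j'=\rho_j^{-2}\omega_j,\qquad\tilde\omega_j=\rho_j^{-2}(\omega_j)_{\rho_j^2},\qquad\hat\omega_j=\rho_j^{-2}(\omega_j)_{r_j^2}.$$
Then $\Ric(\tilde\omega_j)\ge-\tilde\omega_j$ and $\Ric(\hat\omega_j)\ge-o(1)\hat\omega_j$. The ratios of the three volume forms tend to $1$. Along a subsequence, the three metrics, based at $x_j$, have the same pointed Gromov-Hausdorff limit.
\end{cor}

\begin{proof}
We have $\Ric(\hat\omega_j)\ge-\sqrt{\eta(r_j)}\,\hat\omega_j$. On balls of radius $D$, the distances of $\omega_j'$ and $\hat\omega_j$ differ by at most $C\sqrt{\eta(r_j)}\,D+C\eta(r_j)^{1/4}$. The rest follows directly from Theorem \ref{thm-approx} and Gromov's compactness theorem.
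\end{proof}

In particular, the splitting theorem of [CC1] holds on all these limits.

\vskip3mm

\section{Monotonicity and existence of metric cones}

Corollary \ref{blow-up} treats one scale at a time. It does not prevent the volume ratio from drifting slowly, or from tending to zero. For that we need a monotone quantity. Let $H^{\omega_t}$ be the heat kernel of $\omega_t$, and define
$$\theta(x,t)=(4\pi t)^nH^{\omega_t}_{2t}(x,x).$$
This expression equals $1$ on $\mathbb C^n$. By (\ref{gaussian}), Theorem \ref{thm-approx} and the volume comparison for $\omega_t$,
\begin{align}\label{theta-volume}
C^{-1}\le\theta(x,r^2)\,\frac{\vol_\omega(B_x(r))}{r^{2n}}\le C,\qquad r\le r_0.
\end{align}

\begin{prop}\label{monotone}
The function $e^{C\eta(\sqrt t)}\,\theta(x,t)$ is nondecreasing on $(0,r_0^2]$.
\end{prop}

Both the time and the metric in $\theta$ depend on $t$. We treat them in two lemmas.

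\begin{lem}\label{time}
If $g$ satisfies (\ref{path-1}), then $s\,\partial_s\log\big(s^nH_s(x,x)\big)\ge-C\epsilon$ at $s=2$.
\end{lem}

\begin{proof}
Let $\phi=-\log H_s$ and $Z=(s^2\Delta\phi-ns)H_s$. From $\partial_s\phi=\Delta\phi-\frac12|\nabla\phi|^2$ and (\ref{bochner}), we get the Li-Yau identity
$$(\partial_s-\Delta)Z=-\frac12\big(|s\nabla^2\phi-g|^2+s^2\Ric(\nabla\phi,\nabla\phi)\big)H_s.$$
For $0<s\le1$ let $I(s)=\int_MZH_{2-s}\,d{\rm v}$. Since $H_s\Delta\phi=\frac12|\nabla H_s|^2/H_s-\Delta H_s$, it follows from (\ref{moments}) that $I(s)\to0$ as $s\to0$. On the other hand,
\begin{align}\label{I1}
I(1)=\int_M\big(|\nabla H_1|^2-nH_1^2\big)d{\rm v}=-\big(s\,\partial_s+n\big)H_s(x,x)\big|_{s=2}.
\end{align}

We have $I'(s)=\int_MH_{2-s}(\partial_s-\Delta)Z\,d{\rm v}$. By (\ref{path-1}) and (\ref{div-form}),
$$-\Ric(\nabla\phi,\nabla\phi)\le\epsilon|\nabla\phi|^2+\dv V+C|\nabla G||\nabla\phi||\nabla^2\phi|,$$
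with $|V|\le|\nabla G||\nabla\phi|^2$. For the last term we use
$$Cs^2|\nabla G||\nabla\phi||\nabla^2\phi|\le|s\nabla^2\phi-g|^2+Cs^2|\nabla G|^2|\nabla\phi|^2+Cs|\nabla G||\nabla\phi|.$$
We integrate the divergence by parts, and bound $H_{2-s}$ and $|\nabla H_{2-s}|$ by (\ref{kernel-2}). Together with (\ref{kernel-1}), this gives
\begin{align*}
I'(s)&\le CH_2(x,x)\int_M\big(\epsilon+|\nabla G|+|\nabla G|^2\big)\big(1+\sqrt s\,|\nabla\phi|\big)^3H_s\,d{\rm v}\\
&\le CH_2(x,x)\,P_{4s}\big(\epsilon+|\nabla G|+|\nabla G|^2\big)(x).
\end{align*}
By (\ref{rescale}) and (\ref{path-1}), $I(1)\le C\epsilon H_2(x,x)$. The lemma now follows from (\ref{I1}).
\end{proof}

\begin{lem}\label{metric}
Along an $(\epsilon,\lambda)$-path, $|\partial_a\log H_2^{g_a}(x,x)|\le C\epsilon$.
\end{lem}

\begin{proof}
For a fixed smooth function $u$, Duhamel's formula gives
$$\dot P_1u=-\int_0^1P_s\langle Q,\ddb P_{1-s}u\rangle\,ds.$$
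By (\ref{bochner}), $\partial_s\big(e^sP_s|\nabla P_{1-s}u|^2\big)\ge P_s|\nabla^2P_{1-s}u|^2$. Hence
$$\int_0^1P_s|\nabla^2P_{1-s}u|^2ds\le C\|\nabla u\|^2.$$
With (\ref{path-2}) and (\ref{rescale}) we obtain $\|\dot P_1u\|\le C\epsilon\|\nabla u\|$.

Now $H_2(x,x)=\int_MH_1^2\,d{\rm v}$, and the measure $H_1\,d{\rm v}$ represents the functional $u\mapsto P_1u(x)$. Therefore
$$\partial_aH_2(x,x)=2(\dot P_1H_1)(x)-\int_M(\tr\,Q)H_1^2\,d{\rm v}.$$
By (\ref{kernel-2}) and (\ref{path-2}), both terms are bounded in absolute value by $C\epsilon H_2(x,x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{monotone}]
Let $g_a=\omega_{(1+a)t}/t$. By Corollary \ref{is-path} this is a $(Cm(\sqrt t),1)$-path, and
$$\theta(x,(1+a)t)=\big(4\pi(1+a)\big)^nH^{g_a}_{2(1+a)}(x,x).$$
Differentiating at $a=0$ and using the two lemmas, we get $t\,\partial_t\log\theta\ge-Cm(\sqrt t)$. Since $t\,\partial_t\eta(\sqrt t)=\frac12m(\sqrt t)$, the proposition follows.
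\end{proof}

\begin{proof}[Proof of (\ref{bishop-gromov}) and Theorem \ref{thm-main} i)]
Inequality (\ref{bishop-gromov}) follows from Proposition \ref{monotone} and (\ref{theta-volume}). It implies volume doubling at scales below $r_0$, and hence precompactness. Letting $\rho\to0$, it also gives $\vol(B_x(r))\le Cr^{2n}$.

Assume now that $\vol(B_{p_i}(1))\ge v$. Along a subsequence the volume measures converge to a measure $\mu$ on $Y$. By doubling and (\ref{bishop-gromov}),
\begin{align}\label{ahlfors}
cr^{2n}\le\mu(B_y(r))\le Cr^{2n},\qquad r\le r_0,
\end{align}
where $c>0$ is uniform for $y$ in a bounded set.

Fix $y\in Y$ and $x_i\to y$. By Proposition \ref{monotone} and Helly's theorem, we may assume that $\theta(x_i,t)$ converges to a function $\theta(t)$ for every $t$. By the same proposition and (\ref{theta-volume}), $\theta(t)$ has a positive limit $\theta_0$ as $t\to0$.

Let $(T,o)$ be a tangent cone at $y$, obtained from scales $\rho_j\to0$. Choose $i=i(j)$ large enough and apply Corollary \ref{blow-up} to $(M_i,\omega_i;x_i)$. The metrics $\hat\omega_j$ exhibit $T$ as a non-collapsed limit of manifolds with $\Ric\ge-o(1)$. By [CC1], [CC2], the volume measures converge to $\mathcal H^{2n}$, the ratio
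$$\vartheta_T(r)=\mathcal H^{2n}(B_o(r))/\vol_{\mathbb R^{2n}}(B_0(r))$$
is nonincreasing, and $T$ is a metric cone with vertex $o$ if this ratio is constant. The metrics $\tilde\omega_j$ converge to $T$ as well. By Ding's convergence theorem for heat kernels under a lower Ricci bound [Di],
\begin{align}\label{limit-kernel}
(4\pi)^nH_2^T(o,o)=\lim_j\theta(\rho_j^2)=\theta_0.
\end{align}

If $T$ is a metric cone with vertex $o$, its heat kernel based at $o$ is
$$\vartheta_T^{-1}(2\pi s)^{-n}e^{-d(o,\cdot)^2/(2s)}$$
(cf. [Di]). In that case (\ref{limit-kernel}) says that $\vartheta_T=1/\theta_0$.

For a general $T$, take a blow-up $T_0$ of $T$ at $o$ and a blow-down $T_\infty$. Both are tangent cones of $Y$ at $y$, since the set of these is closed under rescaling and under limits. Their volume ratios are the constants $\vartheta_T(0+)$ and $\vartheta_T(\infty)$, so both are metric cones. It follows that $\vartheta_T(0+)=\vartheta_T(\infty)=1/\theta_0$. Hence $\vartheta_T$ is constant, and $T$ is a metric cone.
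\end{proof}

The proof shows that all tangent cones at $y$ have the same volume ratio. In particular, if one of them is $\mathbb R^{2n}$, then $y\notin\cS$.

\vskip3mm

\section{Structure of singular set}

We start with a rigidity property of $\theta$.

\begin{lem}\label{almost-flat}
For each $\epsilon>0$ there is $\delta=\delta(\epsilon,n,\Lambda,m)>0$ with the following property. If $(M,\omega)\in\cK$, $\rho\le\delta$ and $\theta(x,\rho^2)\le1+\delta$, then
$$d_{GH}(B_x(\rho),B_0(\rho))\le\epsilon\rho,$$
where $B_0(\rho)\subset\mathbb R^{2n}$.
\end{lem}

\begin{proof}
Otherwise Corollary \ref{blow-up} and (\ref{theta-volume}) produce a non-collapsed limit $(T,o)$ of manifolds with $\Ric\ge-o(1)$, which is not Euclidean and has $H_2(o,o)\le(4\pi)^{-n}$. Let $E_s=(2\pi s)^{-n}e^{-d(o,\cdot)^2/(2s)}$. By the Laplacian comparison, $E_s$ is a subsolution of the heat equation. So $P_1E_1(o)\ge E_2(o)=(4\pi)^{-n}$, and
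$$(4\pi)^{-n}\ge\int_TH_1^2\ge2\int_TH_1E_1-\int_TE_1^2\ge2(4\pi)^{-n}-\int_TE_1^2.$$
Thus $\int_TE_1^2$ is at least its Euclidean value $(4\pi)^{-n}$. By Bishop's inequality, every ball about $o$ has Euclidean volume. Then $T=\mathbb R^{2n}$ by [CC2], a contradiction.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm-main}]
By Corollary \ref{blow-up}, each tangent cone $T$ of $Y$ is a non-collapsed limit of K\"ahler manifolds with Ricci curvature bounded below. Hence $\dim\cS_k(T)\le k$ [CC2], and $\cS_{2k+1}(T)=\cS_{2k}(T)$ ([CCT]; see also [WZ, Proposition 8.5]).

ii) Since $T$ is its own tangent cone at the vertex, its maximal Euclidean factor has even dimension. This gives $\cS_{2k+1}=\cS_{2k}$. By the last remark of Section 4, $\cS=\cS_{2n-1}=\cS_{2n-2}$.

For the dimension bound, consider the closed set $A_j$ of points $y$ with the following property: for all $r<1/j$, the ball $B_y(r)$ is at pointed Gromov-Hausdorff distance at least $r/j$ from the $r$-ball about the vertex of any metric cone which splits off $\mathbb R^{k+1}$. By i), $\cS_k=\bigcup_jA_j$. Suppose that $\mathcal H^l(A_j)>0$ for some $l>k$. Blow up at a point where $A_j$ has positive upper density for the Hausdorff content $\mathcal H^l_\infty$. Along a suitable sequence, the rescaled sets converge to a subset of $\cS_k(T)$. This subset has positive content, since the content is upper semicontinuous on compact sets. This contradicts $\dim\cS_k(T)\le k$.

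iii) By ii) and (\ref{ahlfors}), $\cS$ is a null set for both $\mathcal H^{2n}$ and $\mu$. At $y\notin\cS$, every blow-up of $\mu$ is Lebesgue measure. Let $b$ be the volume of the unit ball in $\mathbb R^{2n}$. Then $\mu(B_y(r))=(b+o(1))r^{2n}$, and Vitali's covering theorem gives $\mathcal H^{2n}\le\mu$. By the isodiametric inequality, $\mu(A)\le(b+o(1))({\rm diam}\,A/2)^{2n}$ for sets $A\ni y$ of small diameter. This gives $\mu\le\mathcal H^{2n}$.

iv) Let $y\notin\cS$ and $x_i\to y$, and let $\delta$ be as in Lemma \ref{almost-flat}. By Corollary \ref{blow-up} and the convergence of heat kernels, for small $r$ and large $i$ we have $\theta(\cdot,r^2)\le1+\delta/2$ on $B_{x_i}(r)$. If $r$ is small enough, Proposition \ref{monotone} gives $\theta(\cdot,\rho^2)\le1+\delta$ there for all $\rho\le r$. Passing to the limit, every ball of radius $\rho\le r$ centered in $B_y(r/2)$ is $\epsilon\rho$-close to a Euclidean ball. For $\epsilon=\epsilon(n)$, the Reifenberg theorem for metric spaces [CC2, Appendix 1] shows that $Y$ is a manifold near $y$.
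\end{proof}

For Theorem \ref{thm-codim4} we use the following known result. It is the case $f=0$ of [WZ, Lemma 6.8], and goes back to [Ch].

\begin{lem}\label{cheeger}
Let $(N_j,g_j;x_j)$ be compact K\"ahler manifolds of complex dimension $n$ with
$$\Ric(g_j)\ge-o(1)g_j,\qquad\vol(B_{x_j}(1))\ge v>0,\qquad\int_{B_{x_j}(2)}|\Ric(g_j)|\,d{\rm v}\to0.$$
If they converge to a metric cone $\mathbb R^{2n-2}\times C(X)$, based at its vertex, then this cone is $\mathbb R^{2n}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm-codim4}]
Since $\cS_{2n-3}=\cS_{2n-4}$, it suffices to show that a tangent cone $T$ which splits off $\mathbb R^{2n-2}$ is Euclidean. Realize $T$ as in Corollary \ref{blow-up}, with scales $\rho_j$ and indices $i=i(j)$. We omit the index $j$. The form $\sigma=\alpha+\Lambda\omega$ is closed and semipositive. By (\ref{upper}) and the upper volume bound, we can take $i(j)$ so large that
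\begin{align}\label{small-mass}
\int_{B'(n+4)}\sigma\wedge\omega'^{\,n-1}\to0.
\end{align}
Here $B'(s)$ is the $\omega'$-ball of radius $s$ about the base point $x$.

We first transfer (\ref{small-mass}) to $\hat\omega$. Let $F=F_{r^2}$. By (\ref{c0}), the oscillation of $F$ on $B'(n+4)$ is at most $Cm(r)$. We have $\hat\omega=\omega'+\ddb\psi$, where $\psi=\eta(r)^{-1/2}(F-F(x))$. Since $m\le\eta$, we get $|\psi|\le1$ on $B'(n+4)$ for large $j$.

Let $S$ be a closed positive $(n-1,n-1)$-form and $\chi$ a cut-off function. Integrating $\chi^2\,\ddb e^\psi\wedge S$ by parts and using the Cauchy-Schwarz inequality, we obtain
$$\int\chi^2e^\psi\,\hat\omega\wedge S\le\int e^\psi\big(\chi^2\omega'+\sqrt{-1}\partial\chi\wedge\bar\partial\chi\big)\wedge S.$$
Choosing $\chi$ with $|\nabla\chi|_{\omega'}\le2$, we get
$$\int_{B'(s)}\hat\omega\wedge S\le C\int_{B'(s+1)}\omega'\wedge S,\qquad s\le n+3.$$
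We apply this successively to $S=\sigma\wedge\hat\omega^k\wedge\omega'^{\,n-2-k}$. By (\ref{small-mass}),
\begin{align}\label{small-mass-2}
\int_{B'(4)}\sigma\wedge\hat\omega^{n-1}\to0.
\end{align}

Now we work with $\hat\omega$. By [CC1, Theorem 6.33], there is a function $0\le\zeta\le1$, supported in the ball of radius $3$ and equal to $1$ on the ball of radius $2$, with $|\Delta\zeta|\le C$. By (\ref{ricci-formula}), $\Ric(\hat\omega)\le\sigma-\ddb F$. Hence
$$\int\zeta\,\tr_{\hat\omega}\Ric(\hat\omega)\,d{\rm v}\le\int\zeta\,\tr_{\hat\omega}\sigma\,d{\rm v}-\int(F-F(x))\Delta\zeta\,d{\rm v}.$$
The right side tends to zero by (\ref{small-mass-2}) and the oscillation bound for $F$. Since $\Ric(\hat\omega)\ge-o(1)\hat\omega$, the integral of $|\Ric(\hat\omega)|$ over the ball of radius $2$ tends to zero. By Lemma \ref{cheeger}, $T=\mathbb R^{2n}$.
\end{proof}

\vskip3mm

\section{Appendix: Necessity of the Dini condition}

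Here we prove Theorem \ref{thm-sharp}. We shorten many circles by a deformation spread over many scales. A similar effect occurs in the scalar curvature examples of Lee-Naber-Neumayer [LNN]. Taking products with a flat torus, we may assume $n=2$.

Let $M=\mathbb C^2/(\mathbb Z^2+\sqrt{-1}\mathbb Z^2)$, with coordinates $z=x+\sqrt{-1}y$. Let $u(y)$ be a smooth function with $D^2u>0$ such that $u-|y|^2/2$ is periodic. Then $\omega=2\ddb u$ is the K\"ahler form of
$$u_{ij}(dx^idx^j+dy^idy^j).$$
This metric has volume $1$, and $\Ric(\omega)+\ddb f=0$ for $f=\log\det D^2u$.

We first construct $u$ near $y=0$. Fix a smooth function $\chi$, supported in $\{|y|<1\}$ and equal to $1$ on $\{|y|\le\frac12\}$. Put
$$w_\delta(y)=\frac12\chi(y)\big((e^{-\delta}-1)y_1^2+(e^\delta-1)y_2^2\big).$$
Let $\delta_k=c\,m(4^{-k})$, where $c$ is a small absolute constant. Since $m$ is not Dini, $\sum\delta_k=\infty$. Given a large integer $N$, choose $k_0$ with $4^{-k_0}\le N^{-3}$. For $k\ge k_0$ set
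$$s_k=\sum_{j=k_0}^{k-1}\delta_j,\qquad A_k={\rm diag}(e^{-s_k/2},e^{s_k/2}),\qquad E_k=\{|A_ky|<4^{-k}\}.$$
The numbers $\delta_k$ are small, so $E_{k+1}\subset\frac13E_k$. Choose $k_1$ with $e^{-s_{k_1}/2}\le1/N$, and define
$$u=\frac12|y|^2+\sum_{k=k_0}^{k_1-1}16^{-k}w_{\delta_k}(4^kA_ky).$$
By induction, the sum of the terms up to index $k$ equals $\frac12|A_{k+1}y|^2$ on $\frac12E_k$. On $E_k\setminus E_{k+1}$ the Hessian of $u$ is within a factor $2$ of $A_k^2$. It follows that the disc $E_{k_0}$ has diameter at most $CN^{-3}$ for the metric $u_{ij}dy^idy^j$. Over $y=0$, the circles in the $x_1$-direction have length at most $1/N$.

We perform this modification around each point of $N^{-1}\mathbb Z^2$. Around each point of $N^{-1}(\mathbb Z+\frac12)^2$ we perform it with $y_1$ and $y_2$ exchanged. Call the resulting metric $\omega_N$.

Let us check the modulus of $f$. Since $\det A_k=1$, $f$ is a sum of functions with disjoint supports, one for each shell $E_k\setminus\frac12E_k$ around each center. Such a function $f_k$ satisfies $|f_k|\le C\delta_k$ and $|\nabla f_k|_{\omega_N}\le C4^k\delta_k$. By the concavity of $m$,
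$$|f_k(p)-f_k(p')|\le C\delta_k\min\{1,4^kd(p,p')\}\le Cc\,m(d(p,p')).$$
At most two summands contribute to $f(p)-f(p')$. Hence $(M,\omega_N)\in\mathcal K(2,0,m)$ if $c$ is small.

The projection to the $y$-torus is a Riemannian submersion. The base metric is the standard one outside $2N^2$ discs, each of diameter at most $CN^{-3}$ in both metrics. So its distance differs from the standard distance by at most $C/N$. Every point of $M$ lies within $C/N$ of a short $x_1$-circle and of a short $x_2$-circle. Hence every fibre has diameter at most $C/N$ in $M$. Therefore $(M,\omega_N)$ converges to $\mathbb R^2/\mathbb Z^2$. For large $N$ its diameter is less than $\frac34$, so unit balls have volume $1$.

Finally, let $p$ lie over $y=(\frac1{2N},0)$. The ball $B_p(\frac1{4N})$ is Euclidean and has volume at most $CN^{-4}$. The ball $B_p(C/N)$ contains the full preimage of the disc of radius $\frac1{4N}$ about $y$, so it has volume at least $C^{-1}N^{-2}$. Thus the doubling constants are unbounded, and Theorem \ref{thm-sharp} is proved.

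\vskip3mm

\end{document}
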